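\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newcommand{\K}{\mathbb K}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Ha}{\mathbb H}
\newcommand{\G}{\mathsf G}\newcommand{\Hp}{\mathbf H^{p,q}}\newcommand{\Pj}{\mathbf P}
\newcommand{\sS}{\mathcal S}\newcommand{\sK}{\mathcal K}\newcommand{\sJ}{\mathcal J}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\im}{\operatorname{Im}}\newcommand{\re}{\operatorname{Re}}
\newcommand{\Jac}{\operatorname{Jac}}\newcommand{\Hom}{\operatorname{Hom}}

\title{Anosov limit spheres in complex and quaternionic pseudo-hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

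\begin{document}
\begin{abstract}
We study Anosov groups of isometries of the pseudo-hyperbolic space $\Hp_\K$, with $p\geq q+2$, whose limit set has the largest possible dimension. Over the complex numbers we show, with no regularity assumption, that the limit set bounds a spacelike complex submanifold. The group is then virtually the fundamental group of a smooth projective variety, and the representation comes from a variation of Hodge structure. Over the quaternions we show that the group is a lattice in $\mathsf{Sp}(p,1)\times\mathsf{Sp}(q)$. As an application, we prove the geometric fibration conjecture for $\mathsf{SU}(2k,2)/\mathsf{Sp}(k,1)$, $k\geq2$, with an algebraic base.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This article carries the correspondence between limit sets and maximal submanifolds of pseudo-hyperbolic spaces over to the complex numbers and the quaternions.

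Let $\K$ be $\R$, $\C$ or $\Ha$, and let $d$ be its real dimension. Consider a right $\K$-vector space $E$ with a Hermitian form of signature $(p,q+1)$, and let $\G$ be its isometry group. The \emph{pseudo-hyperbolic space} is
$$\Hp_\K=\{y\in\Pj(E)\mid y\text{ is a negative line}\}.$$
Its boundary, the \emph{Einstein Universe}, is the set of isotropic lines.

We call a discrete subgroup $\Gamma$ of $\G$ \emph{Anosov} if it is Anosov with respect to the stabiliser of an isotropic line \cite{Lab,GW}. It then has a limit set $\Lambda$ in the Einstein Universe. For $p>q$ the topological dimension of $\Lambda$ is at most $dp-1$, and we say that $\Gamma$ is \emph{full} when equality holds. The obvious full groups are the \emph{standard} ones: they preserve a subspace of signature $(p,1)$, and are cocompact lattices in its stabiliser.

Over the reals, full groups are the subject of a rich theory. For $p=2$, Labourie, Toulisse and Wolf proved that the limit curve bounds a unique complete maximal surface \cite{LTW}. Labourie and Toulisse then built a theory of quasicircles and a universal Teichm\"uller space on this fact \cite{LT}. Seppi, Smith and Toulisse solved the Plateau problem for every $p$ \cite{SST}, and Beyrer and Kassel showed that these groups fill entire components of character varieties \cite{BK}. Examples include bendings of real hyperbolic lattices, Coxeter groups \cite{LM} and Gromov--Thurston manifolds \cite{MST}.

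Our first result says that over the complex numbers the Plateau problem has a holomorphic solution. A condition on dynamics and dimension thus produces an algebraic variety.

\begin{theo}\label{A}{\sc[Algebraicity]}
Let $\K=\C$ and $p\geq q+2$, and let $\Gamma$ be a full Anosov group. Then $\Lambda$ is the boundary at infinity of a $\Gamma$-invariant, properly embedded, spacelike complex submanifold $W$ of $\Hp_\C$. This submanifold is homeomorphic to $\R^{2p}$, and $\Gamma$ acts on it properly and cocompactly.

If $\Gamma$ is torsion free, then $W/\Gamma$ is a smooth projective variety, and the inclusion of $\Gamma$ in $\G$ is the monodromy of a polarised complex variation of Hodge structure with Hodge numbers $(1,p,q)$.
\end{theo}

In particular $\Gamma$ is virtually a K\"ahler group. It is therefore not isomorphic to a real hyperbolic lattice \cite{CT}, and it does not act geometrically on a $\mathrm{CAT}(0)$ cube complex \cite{DP}. Over the quaternions only the obvious groups remain.

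\begin{theo}\label{B}{\sc[Quaternionic rigidity]}
Let $\K=\Ha$ and $p\geq q+2$. Every full Anosov group is standard: it is conjugate to a cocompact lattice in $\mathsf{Sp}(p,1)\times\mathsf{Sp}(q)$.
\end{theo}

These results apply to compact quotients of homogeneous spaces. Let $\G/\mathsf H$ be a reductive homogeneous space, with maximal compact subgroups $\mathsf K_{\mathsf H}\subset\mathsf K$. Tholozan's \emph{geometric fibration conjecture} \cite{Tho} predicts that a compact quotient of $\G/\mathsf H$ fibres over a closed aspherical manifold, the fibres being translates of $\mathsf K/\mathsf K_{\mathsf H}$. It is known for the group manifolds $\mathsf{SO}(n,1)$ \cite{GK} and for $\mathsf{SO}(2n,2)/\mathsf U(n,1)$ \cite{MST,KT}; see \cite{KMT} for a recent account. We prove it for another infinite family.

\begin{theo}\label{C}{\sc[Compact quotients]}
Let $k\geq2$, and let $\Gamma$ be a torsion free discrete subgroup of $\mathsf{SU}(2k,2)$ acting properly and cocompactly on $\mathsf{SU}(2k,2)/\mathsf{Sp}(k,1)$. Then the quotient is a smooth fibre bundle over an aspherical projective manifold of complex dimension $2k$ with fundamental group $\Gamma$. Its fibres are translates of $\mathsf K/\mathsf K_{\mathsf H}$.
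\end{theo}

Earlier rigidity theorems for limit sets in pseudo-hyperbolic geometry, such as those of \cite{LT,PSW,Bog}, assume that the limit set is regular, and bounds on the dimension of limit sets go back to \cite{CTs}. The passage from Hodge theory to Anosov representations has been studied over curves in \cite{Fil,BDL}, and surfaces in $\mathbf H^{2,n}_\C$ appear in \cite{LZ}. Theorem \ref{A} goes in the opposite direction.

The difficulty is that $\Lambda$ is \emph{a priori} only a topological manifold. We renormalise it by the action of $\Gamma$ on triples, as is done for loops in \cite{LT}, and use density points in the manner of Mostow and Sullivan. We show that near almost every point $\Lambda$ flattens along isotropic directions. This yields \emph{linear} Cauchy--Riemann equations on slices of $\Lambda$, valid in the sense of distributions. Over $\C$ we then fill in the slices with complex balls, which replaces the theorem of Harvey and Lawson \cite{HL}. Over $\Ha$ the equations have only affine solutions.

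Two questions are not addressed here. The slices carry no equation when $p=q+1$, so we say nothing about that case. We also do not decide whether a non standard group exists in the range of Theorem \ref{A}; the theorem turns this into a question about projective varieties.

\subsection{Description of the paper}
\begin{enumerate}
\item Section \ref{s:ein} introduces charts of the Einstein Universe. We show that a full limit set meets every maximal isotropic subspace, and that $\Gamma$ contains a \emph{regular} element.
\item Section \ref{s:ren} defines \emph{frames} and proves the Flattening Theorem \ref{flat}.
\item Section \ref{s:cr} derives the Cauchy--Riemann equations.
\item Sections \ref{s:cx}, \ref{s:qu} and \ref{s:cq} prove Theorems \ref{A}, \ref{B} and \ref{C} respectively.
\end{enumerate}

\section{The Einstein Universe and full limit sets}\label{s:ein}

From now on $\K$ is $\C$ or $\Ha$, and Hermitian forms are linear in the second variable. We write $m=p-q-1$ and, except in Lemma \ref{dim}, we assume $m\geq1$.

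\subsection{Heisenberg charts}
Write $E=\K\oplus E_1\oplus\K$, where $E_1$ has signature $(p-1,q)$ and
$$\br{(u,A,w),(u',A',w')}=\br{A,A'}-\bar uw'-\bar wu'.$$
Let $e=(1,0,0)$ and $e'=(0,0,1)$, and denote by $0$ and $\infty$ the lines they span. An isotropic line not orthogonal to $\infty$ is spanned by a unique vector $(1,A,\frac12\br{A,A}+t)$, where $(A,t)$ belongs to $N=E_1\times\im\K$. The law
$$(A,t)(A',t')=(A+A',\,t+t'+\im\br{A,A'})$$
makes $N$ a group, whose left translations come from $\G$. If $x^{-1}x'=(A,t)$, the corresponding vectors satisfy
\begin{equation}\label{pair}
\br{x,x'}=-\tfrac12\br{A,A}-t.
\end{equation}
We set $\varrho(x,x')=|\br{x,x'}|^{1/2}$.

An element of $\G$ fixing $0$ and $\infty$ is a product of three commuting elements:
\begin{itemize}
\item a dilation $\delta_r(A,t)=(rA,r^2t)$;
\item an isometry $g$ of $E_1$;
\item a \emph{phase} $(u,A,w)\mapsto(\lambda u,A,\lambda w)$, with $|\lambda|=1$.
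\end{itemize}
Dilations multiply $\varrho$ by $r$. Translations, isometries of $E_1$ and phases preserve it.

A maximal isotropic subspace $I$ of $E_1$ is an abelian subgroup of $N$. Let $\pi_I:N\to N/I$ be the projection. A coset $xI$ is the trace on $N$ of a maximal isotropic subspace of $E$ that does not contain $\infty$. Call a set of isotropic lines \emph{transverse} if no two of them are orthogonal.

\begin{lemma}\label{dim}
In signature $(p',q')$, a compact transverse set has dimension at most $d\max(p',q')-1$.
\end{lemma}
\begin{proof}
Changing the sign of the form, assume $p'\geq q'$, and put one point of the set at $\infty$. The rest of the set injects in $N/I$, which is a Euclidean space of dimension $dp'-1$.
\end{proof}

\subsection{Full groups}
We use the following facts about a non elementary Anosov group $\Gamma$, see \cite{GW,GGKW}.
\begin{enumerate}
\item[(A1)] The group $\Gamma$ is Gromov hyperbolic. Its limit set $\Lambda$ is transverse and equivariantly homeomorphic to $\partial\Gamma$. Hence $\Gamma$ acts minimally on $\Lambda$, and cocompactly on triples of distinct points.
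\item[(A2)] A divergent sequence in $\Gamma$ has a subsequence that converges to some $x^+\in\Lambda$, locally uniformly outside $\Pj((x^-)^\perp)$, for some $x^-\in\Lambda$. Elements of infinite order are proximal, and their attracting lines form a dense subset of $\Lambda$.
\item[(A3)] The virtual cohomological dimension of $\Gamma$ is $\dim\Lambda+1$ \cite{BM}.
\end{enumerate}
Let $\Gamma$ now be full, and let $\sS$ be the space of maximal isotropic subspaces of $E$.

\begin{proposition}\label{fill}{\sc[Filling]}
Every $J$ in $\sS$ contains exactly one point $\pi(J)$ of $\Lambda$, and $\pi$ is continuous. If $\infty\in\Lambda$, each $\pi_I$ is a homeomorphism from $\Lambda\setminus\{\infty\}$ to $N/I$.
\end{proposition}
\begin{proof}
Assume $\infty\in\Lambda$. Some compact subset of $\Lambda\setminus\{\infty\}$ has dimension $dp-1$, so its image by $\pi_I$ contains an open ball \cite[Chapter IV]{HW}. Since $\pi_I$ is injective on $\Lambda\setminus\{\infty\}$, an open subset of $\Lambda$ is homeomorphic to that ball. By minimality, $\Lambda$ is a closed manifold.

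The space $\sS$ is the connected Stiefel manifold of isometries $\K^{q+1}\to\K^p$. The subspaces through a given isotropic line form a submanifold of codimension $dp-1$. Hence the pairs $(x,J)$ with $x\in\Lambda$ and $x\subset J$ form a closed manifold of the same dimension as $\sS$. It injects in $\sS$ by transversality, and we conclude by invariance of domain. The last statement follows from the description of the cosets of $I$.
\end{proof}

\begin{lemma}\label{span}
The span of $\Lambda$ is non degenerate, of signature $(p,q'+1)$ with $0\leq q'\leq q$. Every finite index subgroup of $\Gamma$ acts irreducibly on it.
\end{lemma}
\begin{proof}
The set $\Lambda$ projects to a transverse set in the quotient of its span by the radical. By Lemma \ref{dim}, this quotient has $p$ positive directions, which forces the radical to vanish. By (A2), a subspace invariant under a finite index subgroup is either orthogonal to $\Lambda$ or contains it.
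\end{proof}

If $q'=0$, then $\Lambda$ is the whole boundary of a hyperbolic space and $\Gamma$ is standard. Theorems \ref{A} and \ref{B} are clear in that case. To prove them in general we may replace $E$ by the span of $\Lambda$. Thus, \emph{until the end of Section \ref{s:qu}, we assume that $\Lambda$ spans $E$ and that $q\geq1$.}

\subsection{Regular elements}
Call a semisimple element of $\G$ \emph{regular} if the fixed space of its hyperbolic part is positive definite.

\begin{proposition}\label{reg}
The group $\Gamma$ contains a regular element.
\end{proposition}
\begin{proof}
Passing to a subgroup of finite index, we assume that $\Gamma$ lies in the identity component $\mathsf Z$ of its Zariski closure. By Lemma \ref{span}, $\mathsf Z$ is reductive. Its centre preserves every line of $\Lambda$ and the pairings between them, and is therefore compact.

By Benoist's theorem \cite{Ben}, the limit cone of $\Gamma$ in $\mathsf Z$ has non empty interior. We can thus choose $\gamma$ in $\Gamma$ with hyperbolic part $\exp(\alpha)$, where $\alpha$ lies in an open Weyl chamber of a Cartan subspace $\mathfrak a$, and no non zero weight of $\mathfrak a$ in $E$ vanishes at $\alpha$. This element is semisimple. We must show that the zero weight space $E^0$ is positive definite.

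Let $\chi$ be the highest weight, and $\mathfrak z_\beta$ the restricted root spaces. The weight spaces $E^\chi$ and $E^{-\chi}$ are the attracting and repelling lines of $\gamma$, which we take to be $0$ and $\infty$. Let $\Theta$ be an involution of $E$ such that $\br{\Theta\cdot,\cdot}$ is a positive definite Hermitian form, and such that conjugation by $\Theta$ is a Cartan involution $\theta$ of $\mathsf Z$, equal to $-1$ on $\mathfrak a$. We normalise so that $\Theta e=-e'$. Consider the real subspace $T=\mathfrak z_{-\chi}e$ of $E^0$.

\smallskip\noindent{\sc First step:} \emph{$T$ contains positive vectors $v,v'$ with $\im\br{v,v'}\neq0$.}
Let $I$ be the sum of a maximal isotropic subspace of $E^0$ and of the weight spaces in $E_1$ whose weight is negative at $\alpha$. Then $I^\perp/I$ is positive definite of dimension $m\geq1$. By Proposition \ref{fill}, each class in $I^\perp/I$ has a representative $A$ such that $(A,0)\in\Lambda$.

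Let $A^0$ be the component of $A$ in $E^0$, and $\delta_s$ the dilation part of $\gamma$. Choose $j\to\infty$ so that the elliptic part of $\gamma^j$ tends to the identity. Then $s^{-j}\gamma^j(A,0)$ tends to $(A^0,0)$. Now $\Lambda$ lies in the compact orbit $\mathsf Z\cdot0$, so $A^0$ is tangent to that orbit. Comparing weights gives $A^0\in T$. The products between such vectors $A^0$ are those of the classes in $I^\perp/I$, which proves this step.

\smallskip\noindent{\sc Second step:} \emph{$\chi$ and $2\chi$ are roots, and $\Theta$ is the identity on $T$.}
Take $Y\in\mathfrak z_{-\chi}$ and $v=Ye$. For $u\in E^0$, skew-adjointness gives $Yu=e'\br{v,u}$. With the obvious notation we get $[Y,Y']e=2e'\im\br{v,v'}$, so $2\chi$ is a root.

Since $[Y,\theta Y]$ lies in $\mathfrak a$, it kills $E^0$. Hence
$$0=[Y,\theta Y]v=\Theta v\br{v,v}-v\br{\Theta v,v},$$
and $\Theta v=\pm v$. The subspace $T$ therefore lies in one eigenspace of $\Theta$, and it contains a positive vector.

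\smallskip\noindent{\sc Last step.}
The irreducible component of the root system containing $\chi$ has type $BC$, and $\chi$ is its dominant short root $\varepsilon_1$. The weights of $E$ lie in the root lattice and in the convex hull of the $\pm\varepsilon_i$, so they are $0$ and the $\pm\varepsilon_i$. As $E$ is generated from $E^\chi$ by the negative root spaces, $E^0$ is the sum of the spaces $\mathfrak z_{-\varepsilon_i}E^{\varepsilon_i}$. Each of them is the image of the $\K$-span of $T$ by an element of $\mathsf Z$ that commutes with $\Theta$. Thus $\Theta$ is the identity on $E^0$.
\end{proof}

\section{Renormalisation and flattening}\label{s:ren}

We attach to each ball of $\Lambda$ a transformation that brings it to unit size, and study how these transformations degenerate on small balls.

Write $E_1=\K^q\oplus\K^m\oplus\K^q$, with coordinates $(c,a,f)$ and form $|a|^2-2\re(c^*f)$. Give $E_1$ the Euclidean norm of these coordinates. From now on
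$$I=\{c=0,\ a=0\},\qquad I_0=I\cap\{f_1=0\},$$
and $I'$ denotes an arbitrary maximal isotropic subspace of $E_1$. Let $\mathsf P$ be the group of isometries of $E_1$ that preserve $I_0$ and $I$. An element $g$ of $\mathsf P$ acts on $I/I_0$ by a scalar, whose modulus we denote by $\eta(g)$. This defines a character $\eta$ of $\mathsf P$.

\subsection{Frames}
A \emph{model} is a translate $h\Lambda$ that contains $\infty$; it is \emph{pointed} if it also contains $0$. A family of models is \emph{bounded} if $h$ can be taken in a compact subset of $\G$. In a model, $B(x,r)$ is the set of points $x'\neq\infty$ with $\varrho(x,x')\leq r$.

Identify $N/I'$ with the product of $\im\K$ and the Euclidean orthogonal of $I'$. Its Lebesgue measure is $N$-invariant, and pulls back by $\pi_{I'}$ to a Radon measure $\nu_{I'}$ on each model minus $\infty$. Suppose that $\Phi=x\delta_rg$ maps one model to another. Then
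\begin{equation}\label{jac}
\nu_{I'}(\Phi(F))=r^Q\,\Jac(g^{-1}|_{I'})\,\nu_{g^{-1}I'}(F),
\end{equation}
where $Q=dp+d-2$ and $\Jac$ is the real Euclidean Jacobian. Indeed, $g$ preserves the Haar measure of $N$.

\begin{lemma}\label{unif}
The following hold uniformly in $I'$ and over a bounded family of pointed models. For each $R>0$, the ball $B(0,R)$ is bounded in $N$, and its image by $\pi_{I'}$ contains a neighbourhood of the origin. These images exhaust $N/I'$ as $R\to\infty$.
\end{lemma}
\begin{proof}
By Proposition \ref{fill}, the inverse of $\pi_{I'}$ on $h\Lambda$ depends continuously on $h$, on $I'$ and on the point. This gives the last two assertions. For the first, points of the models that leave every compact subset of $N$ can only accumulate at $\infty$, by transversality. Hence $\varrho(0,x)^2=|\br{e,x}|/|\br{e',x}|$ tends to infinity along them.
\end{proof}

\begin{proposition}\label{frames}{\sc[Frames]}
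There is a compact family $\sK$ of pointed models with the following property. For every ball $B(x,r)$ of every model $\Lambda'$, there is $g\in\mathsf P$ such that $\Phi=x\delta_rg$ satisfies $\Phi^{-1}\Lambda'\in\sK$.
\end{proposition}
We call $\Phi$ a \emph{frame} of the ball, and write $\eta(\Phi)=\eta(g)$.
\begin{proof}
Write $\Lambda'=h\Lambda$. Since $\Lambda'\setminus\{\infty\}$ is connected and unbounded, it contains a point $x'$ with $\varrho(x,x')=r$. Choose $\gamma\in\Gamma$ sending $h^{-1}(\infty,x,x')$ into a fixed compact set of triples. Then choose $k$, in a fixed compact subset of $\G$, sending the first two points of the new triple to $(\infty,0)$.

The element $\Psi=k\gamma h^{-1}$ maps $(\infty,x,\Lambda')$ to $(\infty,0,k\Lambda)$. So $\Psi^{-1}$ is the product of some $x\delta_sg$ and a phase. Moreover $r/s=\varrho(0,\Psi x')$ is bounded above and below. Finally, $g$ is the product of an element of $\mathsf P$ and a Euclidean isometry. It remains to absorb $\delta_{s/r}$, the phase and the Euclidean isometry into $\sK$.
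\end{proof}

The symbols $\lesssim$ and $\asymp$ will stand for inequalities up to constants that do not depend on the ball. By \eqref{jac} and Lemma \ref{unif}, a ball $B$ with frame $x\delta_rg$ satisfies, uniformly in $I'$,
\begin{equation}\label{vol}
\nu_{I'}(B)\asymp r^Q\Jac(g^{-1}|_{I'}).
\end{equation}

\begin{lemma}\label{uniq}
Let $\Phi=x\delta_rg$ and $\Phi'=x'\delta_{r'}g'$ pull a model back into a given bounded family of pointed models. If $r\asymp r'$ and $\varrho(x,x')\lesssim r$, then $\Phi^{-1}\Phi'$ lies in a fixed compact set.
\end{lemma}
\begin{proof}
Write $\Phi^{-1}\Phi'=n\delta_sg''$. By Lemma \ref{unif}, $n\delta_s$ is bounded. So $g''$ maps one pointed model to another within a bounded family, and it preserves unit balls. By \eqref{jac}, the Jacobian of $(g'')^{-1}$ is bounded on every $I'$. The Cartan decomposition then shows that $g''$ is bounded.
\end{proof}

Working in a frame, we see that $\varrho$ satisfies the triangle inequality up to a factor on each model, and that $\nu=\nu_I$ is doubling. Hence Lebesgue's theorems on density points and on differentiation of Radon measures hold for $\nu$ \cite[Chapter I]{St}.

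Let $\eta(x,r)$ be the value of $\eta$ on a frame of $B(x,r)$. By Lemma \ref{uniq}, it changes by a bounded factor if we change the frame, or pass to a nearby ball of comparable radius. We may thus take it to be measurable in $x$.

\subsection{Flattening}
\begin{theorem}\label{flat}{\sc[Flattening]}
For every compact subset $F$ of a model minus $\infty$,
$$\lim_{r\to0}\int_F\eta(x,r)\,{\rm d}\nu(x)=0.$$
\end{theorem}
We first prove two lemmas.

\begin{lemma}\label{dich}
The integral of $\eta(\cdot,r)^{2d}$ on $F$ is bounded for $r\leq1$. For almost every $x$, as $r\to0$, the function $\eta(x,r)$ either tends to $0$ or stays in a compact subset of $(0,\infty)$.
\end{lemma}
\begin{proof}
The group $\mathsf P$ acts on $I_0^\perp/I_0$, which has signature $(m+1,1)$ and coordinates $(c_1,a,f_1)$. Let $o=(1,0,1)$. The Euclidean norm of an isotropic vector $n$ of this space is $|\br{o,n}|$.

Let $B$ be a ball with frame $x\delta_rg$, and let $o_B$ be the multiple of $go$ whose first coordinate is $1$. Then $\br{o_B,o_B}=-2\eta(g)^2$. For an isotropic vector $n$ with first coordinate $1$, let $I(n)=I_0\oplus n\K$. Since $g$ preserves $I_0$, estimate \eqref{vol} gives, uniformly in $n$,
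\begin{equation}\label{ratio}
|n|^d\,\frac{\nu_{I(n)}(B)}{\nu(B)}\asymp|\br{o_B,n}|^d\geq\eta(g)^{2d}.
\end{equation}
Fix $n$, and sum over a cover of $F$ by balls of radius $r$ with bounded overlap. This proves the first assertion.

For almost every $x$, and all $n$ in a countable dense set, the left side of \eqref{ratio} has a finite limit $\rho(n)$ along the balls $B=B(x,r)$. For such an $x$, the vector $o_B$ and the function $\eta(x,r)$ stay bounded. Suppose that $\eta(x,r)$ tends to $0$ along a subsequence. Then $o_B$ accumulates at an isotropic vector $n'$, and
$$\limsup_{r\to0}\eta(x,r)^{2d}\lesssim\rho(n)\lesssim|\br{n',n}|^d.$$
Letting $n$ tend to $n'$ proves the second assertion.
\end{proof}

\begin{lemma}\label{unb}
In every model $\Lambda'$, the function $\log\eta$ is unbounded on balls of radius at most $1$.
\end{lemma}
\begin{proof}
By Proposition \ref{reg}, $\Lambda'$ is preserved by a regular proximal element $\gamma$. After replacing $\gamma$ by its inverse and translating, its attracting line is $0$. Choose $n$, in the unipotent radical of the stabiliser of $0$, sending $\infty$ to the repelling line. Then $\ell=n^{-1}\gamma n$ is the product of a phase and some $\delta_sg$, with $s<1$.

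By proximality, $\ell^{-j}n\ell^j$ tends to the identity. The models
$$\ell^{-j}\Lambda'=(\ell^{-j}n\ell^j)\,n^{-1}\Lambda'$$
therefore form a bounded family. By Lemma \ref{uniq},
$$\eta(0,s^j)^{-d}\asymp\Jac(g^{-j}|_I)\big/\Jac(g^{-j}|_{I_0}).$$

Filter $E_1$ by the growth rate $\tau$ of vectors under $g^{-j}$, and let $k_\tau(V)$ be the dimensions of the graded pieces of a subspace $V$. The growth rate of $\Jac(g^{-j}|_V)$ is $d\sum\tau\,k_\tau(V)$. The numbers $k_\tau(I)$ and $k_\tau(I_0)$ differ for exactly one $\tau$. This $\tau$ is not zero, because the graded piece of $E_1$ of rate $0$ is positive definite while $I$ is isotropic. So $|\log\eta(0,s^j)|$ grows linearly with $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
Let $\Lambda'$ be the model. Let $Z_L$ be the closure in $N$ of the set of points $x$ of $\Lambda'$ such that $|\log\eta(x,r)|\leq L$ for all $r\leq1$. On $Z_L$ the same bound holds with a larger constant. By Lemma \ref{dich} and uniform integrability, it is enough to prove that $\nu(Z_L)=0$.

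Otherwise, let $x$ be a density point of $Z_L$, and $\Phi_j$ a frame of $B(x,1/j)$. After extraction, $\Lambda_j=\Phi_j^{-1}\Lambda'$ converges to a model $\Lambda_\infty$. By \eqref{jac}, $\Phi_j$ multiplies $\nu$ by a constant. So for each $R$, the complement of $\Phi_j^{-1}Z_L$ in the ball $B(0,R)$ of $\Lambda_j$ has measure tending to $0$. It follows that every point $x'\neq\infty$ of $\Lambda_\infty$ is a limit of points $x_j\in\Phi_j^{-1}Z_L$.

Fix $r\leq1$, and let $\Psi_j$ be a frame of the ball $B(x_j,r)$ of $\Lambda_j$. Then $\Phi_j\Psi_j$ is a frame of $B(\Phi_jx_j,r/j)$. Since $\eta$ is a character, $|\log\eta(\Psi_j)|$ is bounded independently of $j$, $x'$ and $r$. By Lemma \ref{uniq}, applied to $\Psi_j$ and $x_j\delta_r$, the $\Psi_j$ subconverge. Their limit is a frame of the ball $B(x',r)$ of $\Lambda_\infty$. This contradicts Lemma \ref{unb}.
\end{proof}

\section{Cauchy--Riemann equations}\label{s:cr}

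We now turn flattening into a differential equation on the slices of $\Lambda$.

\subsection{The equations}
The functions $c$, $a$ and $b=t+\im(c^*f)$ are coordinates on $N/I$. By Proposition \ref{fill}, a model minus $\infty$ is the graph of a continuous map $f(c,a,b)$. For $v\in\K^m$, the left invariant vector field of $N$ in the direction $v$ projects to the divergence free field
$$X_v=\partial_v+\partial_{\im(a^*v)},$$
where the two terms differentiate in $a$ and in $b$ respectively. The key point is that $X_v$ involves neither $f$ nor $c$. The function $\zeta=\frac12|a|^2+b$ satisfies $X_v\zeta=a^*v$.

\begin{theorem}\label{cr}{\sc[Cauchy--Riemann equations]}
For every $c$, the map $f(c,\cdot,\cdot)$ satisfies, in the sense of distributions,
\begin{equation}\label{eqcr}
X_{v\lambda}f=(X_vf)\lambda\qquad\text{for all }v\in\K^m,\ \lambda\in\K.
\end{equation}
\end{theorem}
\begin{proof}
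By symmetry we need only treat the component $f_1$. By continuity in $c$, it is enough to prove the equation on $N/I$. Fix $v$ and $\lambda$, and write $Df=X_{v\lambda}f-(X_vf)\lambda$. This operator kills the $\K$-affine functions of $(c,a)$.

Let $\Phi=x\delta_rg$ be a frame. Since $g$ preserves $I_0$ and $I$, the linear form $f_1\circ g$ is the sum of a form in $(c,a)$ and of a multiple of $f_1$, by a scalar of modulus $\eta(g)$. Moreover $\Phi$ acts on $(c,a)$ by an affine bijection. By Lemma \ref{unif}, for each fixed $R$ there is thus a $\K$-affine function $\alpha$ of $(c,a)$ such that
\begin{equation}\label{approx}
|f_1-\alpha|\lesssim r\,\eta(x,r)\quad\text{on }B(x,Rr).
\end{equation}
The map $\Phi$ also acts on $N/I$. It sends $X_v$ to $rX_{v'}$ with $|v'|=|v|$, because $g$ acts isometrically on $I^\perp/I$.

Choose a non negative bump function $\psi$ on $N/I$, equal to $1$ on $\pi_I(B(0,1))$ for all models in $\sK$. Choose $R$ so that $\pi_I(B(0,R))$ contains its support for all these models.

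Let $\varphi$ be a real test function. Cover its support by balls $B(x_i,r)$ with $r$-separated centres, and let $\Phi_i$ be frames of these balls. The balls $B(x_i,Rr)$ have bounded overlap. Dividing the functions $\psi\circ\Phi_i^{-1}$ by their sum, we obtain a partition of unity $(\varphi_i)$ on the support of $\varphi$. It satisfies $|X_w(\varphi\varphi_i)|\lesssim1/r$ for $w=v$ and $w=v\lambda$. With $\alpha_i$ given by \eqref{approx}, we get
$$|Df_1(\varphi)|\leq\sum_i|D(f_1-\alpha_i)(\varphi\varphi_i)|\lesssim\sum_i\eta(x_i,r)\,\nu(B(x_i,r))\lesssim\int_F\eta(x,r)\,{\rm d}\nu,$$
where $F$ is a fixed compact set. Theorem \ref{flat} concludes the proof.
\end{proof}

\subsection{Slices}\label{slices}
Call an isotropic subspace $U$ of $E$, of dimension $q$, \emph{free} if it contains no point of $\Lambda$. The corresponding \emph{slice} is $\Lambda_U=\Lambda\cap\Pj(U^\perp)$.

The space $U^\perp/U$ has signature $(m+1,1)$. Let $D_U$ be its ball of negative lines. The points of $\partial D_U$ are the elements $J$ of $\sS$ that contain $U$. By Proposition \ref{fill}, $\Lambda_U$ projects homeomorphically onto $\partial D_U$.

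Given such a $J$, choose the chart so that $\pi(J)=\infty$ and $J=\infty\oplus I$. The free hyperplanes of $J$ are then the subspaces
$$U_c=\{(0,(0,0,f),w)\mid w+c^*f=0\},\qquad c\in\K^q.$$
A direct computation shows that $(a,\zeta)$ are affine coordinates on $\Pj(U_c^\perp/U_c)$. In these coordinates the ball is $\{\re\zeta>\frac12|a|^2\}$, and $\Lambda_{U_c}\setminus\{\infty\}$ is the graph of $f(c,\cdot,\cdot)$. Thus Theorem \ref{cr} describes $\Lambda_U$ over $\partial D_U\setminus\{J\}$, for every $J$ containing $U$.

\section{The holomorphic Plateau problem}\label{s:cx}

In this section $\K=\C$. We fill in each slice with a ball, and then show that these balls fit together.

\subsection{Filling the slices}
Let $U$ be free. Choose a complement of $U$ in $U^\perp$, and an affine chart containing $\overline D_U$. This identifies the non positive lines of $\Pj(U^\perp)\setminus\Pj(U)$ with $\overline D_U\times U$. The slice is the graph of a continuous map $s_U:\partial D_U\to U$.

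Equation \eqref{eqcr} says that $s_U$ satisfies the weak tangential Cauchy--Riemann equations. Since $D_U$ has dimension $m+1\geq2$, Bochner's theorem \cite[Chapter 18]{Ru} extends $s_U$ continuously to $\overline D_U$, and holomorphically to $D_U$. Let $W_U\subset\Hp_\C$ be its graph over $D_U$, and set
$$W=\bigcup_{U\text{ free}}W_U.$$
This set is $\Gamma$-invariant. We will use several times that a holomorphic function on $W_U$ has no isolated zero.

\begin{lemma}\label{miss}
If $y\in W$, then no point of $\Lambda$ is orthogonal to $y$.
\end{lemma}
\begin{proof}
Let $x\in\Lambda$. The set $W_U\cap\Pj(x^\perp)$ is analytic without isolated points. By transversality, it can accumulate on $\Lambda_U$ only at $x$. By the maximum principle, it is empty.
\end{proof}

\begin{lemma}\label{cons}
Let $y\in W$, and let $U'$ be an isotropic subspace of $y^\perp$ of dimension $q$. Then $U'$ is free and $y\in W_{U'}$.
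\end{lemma}
\begin{proof}
Freeness follows from Lemma \ref{miss}. Suppose $y\in W_U$. Both $U$ and $U'$ are maximal isotropic in $y^\perp$, so they are joined by a chain of such subspaces in which neighbours meet in codimension one. We may thus assume that $U\cap U'$ has dimension $q-1$.

Then $Y=W_U\cap\Pj(U'^\perp)$ is cut out of $W_U$ by one equation. It has no isolated point, and $\overline Y\setminus Y\subset\Lambda_{U'}$. Write the points of $\overline Y$ as pairs $(\xi,u)\in\overline D_{U'}\times U'$. The function $u-s_{U'}(\xi)$ is continuous on $\overline Y$, holomorphic on $Y$, and zero on $\overline Y\setminus Y$. Hence it vanishes at $y$.
\end{proof}

Fix $J$ in $\sS$. By these two lemmas, each $y\in W$ lies in $W_{U_c}$ for a unique $c$, determined by $U_c=J\cap y^\perp$. The maps $s_{U_c}$ depend continuously on $c$, since their boundary values do. Hence $W$ is homeomorphic to the product of $\C^q$ and a ball of dimension $m+1$, that is, to $\R^{2p}$.

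\subsection{Extension to the symmetric space}
Let $\mathcal X$ be the space of negative subspaces of $E$ of dimension $q+1$. We see it as the domain of strict contractions from $\C^{q+1}$ to $\C^p$. Its Shilov boundary is $\sS$.

For each isotropic $U$ of dimension $q$, the subspaces $U\oplus y$, with $y$ a negative line of $U^\perp$, form a complex ball in $\partial\mathcal X$. This ball is a copy of $D_U$, and its boundary lies in $\sS$. The next lemma is a case of a classical extension phenomenon, see \cite{RV}.

\begin{lemma}\label{ext}
Suppose that a continuous function on $\sS$ extends holomorphically to each of these balls. Then it is a uniform limit of entire functions. In particular it extends continuously to $\overline{\mathcal X}$, holomorphically on $\mathcal X$ and on each ball.
\end{lemma}
\begin{proof}
These functions form a closed subspace, invariant under $\mathsf K=\mathsf U(p)\times\mathsf U(q+1)$. By the Peter--Weyl theorem, it is enough to treat a finite dimensional invariant subspace $\mathcal E$. Its elements are smooth. They are CR, because the complex tangents of the spheres $\partial D_U$ span the complex tangent of $\sS$.

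Fix $\phi\in\sS$. The orbit of $\phi$ under $\mathsf K_\C$ is the set of injective linear maps. Its complement has codimension $m+1\geq2$, so the orbit is simply connected and the stabiliser of $\phi$ is connected. The CR condition says that the Lie algebra of this stabiliser kills the evaluation at $\phi$, seen in $\mathcal E^*$. Hence $k\phi\mapsto(k^{-1}F)(\phi)$ is a well defined holomorphic extension of each $F\in\mathcal E$ to the orbit. It extends across the complement by Hartogs' theorem.
\end{proof}

By Lemma \ref{miss}, some hyperplane of $\Pj(E)$ misses $\Lambda$. By the maximum principle it also misses every $W_U$. We regard $\pi$ as a map from $\sS$ to the corresponding affine chart.

On $\partial D_U$ the map $\pi$ is constant if $U$ is not free, and extends as the parametrisation of $W_U$ if $U$ is free. By Lemma \ref{ext}, $\pi$ extends to $\overline{\mathcal X}$. The relation $\pi(\Pi)\subset\Pi$ is holomorphic and holds on $\sS$, so it holds everywhere. Lemma \ref{cons} now reads as follows: for a negative line $y$ and any isotropic $U\subset y^\perp$ of dimension $q$,
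\begin{equation}\label{char}
y\in W\quad\Longleftrightarrow\quad\pi(U\oplus y)=y.
\end{equation}
In particular, $W$ is closed in $\Hp_\C$.

\begin{proposition}\label{W}
The set $W$ is a spacelike complex submanifold of dimension $p$.
\end{proposition}
\begin{proof}
For $y\in W$, let $\mathcal X_y$ be the set of $\Pi\in\mathcal X$ that contain $y$. It is a bounded symmetric domain of dimension $pq$, whose Shilov boundary consists of the subspaces $U\oplus y$. By \eqref{char}, $\pi$ is equal to $y$ on $\mathcal X_y$.

The sets $\mathcal X_y$ are therefore disjoint. Their union is the injective image of a manifold of the same dimension as $\mathcal X$, so it is open. It is also closed, since it equals $\pi^{-1}(W)\cap\mathcal X$. Hence $\pi(\mathcal X)=W$, and each $\Pj(\Pi)$ with $\Pi\in\mathcal X$ meets $W$ only at $\pi(\Pi)$.

Let $y=\pi(\Pi)$, and differentiate the relation $\pi(\Pi)\subset\Pi$. The composition of ${\rm d}\pi$ with the projection to $\Hom(y,E/\Pi)$ is the restriction map
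$$\Hom(\Pi,E/\Pi)\longrightarrow\Hom(y,E/\Pi),$$
which is onto. As the fibres of $\pi$ have codimension $p$, the rank of $\pi$ is exactly $p$. By invariance of domain, $W$ is a complex submanifold. It is transverse to every $\Pj(\Pi)$, so its tangent spaces contain no negative vector.

An isotropic vector at $y$ is tangent to some $\Pj(U\oplus y)$. By Lemma \ref{cons}, this projective space meets $W$ only at $y$. The multiplicity of this intersection is one, since nearby negative subspaces meet $W$ once and transversally. So the intersection is transverse, and $W$ has no non zero isotropic tangent vector.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
For $y\in W$, let $T_y\subset E$ be the linear subspace whose projectivisation is tangent to $W$ at $y$. It has signature $(p,1)$. The map $y\mapsto y\oplus T_y^\perp$ from $W$ to $\mathcal X$ is continuous and equivariant, so $\Gamma$ acts properly on $W$.

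Since $W$ is homeomorphic to $\R^{2p}$, and $\Gamma$ has virtual cohomological dimension $2p$ by (A3), the action is cocompact. By (A2) and Lemma \ref{miss}, the orbit of a compact subset of $W$ accumulates only on $\Lambda$. By minimality, $\overline W\setminus W=\Lambda$.

Assume that $\Gamma$ is torsion free. The tautological line bundle, with the metric $-\br{\cdot,\cdot}$, descends to $W/\Gamma$. Its curvature is the K\"ahler form of the induced metric, so $W/\Gamma$ is projective by Kodaira's theorem. Finally, the holomorphic flag $y\subset T_y\subset E$ satisfies Griffiths transversality. On its graded pieces, of dimensions $(1,p,q)$, the Hermitian form is definite with alternating signs. This is the required variation of Hodge structure.\qed

\section{Quaternionic rigidity}\label{s:qu}

In this section $\K=\Ha$. The Cauchy--Riemann equations are then so overdetermined that every slice is a round sphere.

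\begin{lemma}\label{liou}{\sc[Liouville property]}
A continuous solution $f:\Ha^m\times\im\Ha\to\Ha$ of \eqref{eqcr} is an affine function of $(a,\zeta)$.
\end{lemma}
\begin{proof}
Convolution on the left commutes with the fields $X_v$, and the affine functions form a finite dimensional space. We may thus assume that $f$ is smooth.

Let $S(w,v)=X_wX_vf$, which is right linear in $v$. Since $[X_w,X_v]=2\partial_{\im(w^*v)}$, the difference $S(w,v)-S(v,w)$ depends, at a given point, only on $w^*v$. Using $S(v,wi)=S(v,w)i$, we see that the same holds for
$$S'(w,v)=S(wi,v)-S(w,v)i.$$
It therefore holds for $S'(w,vj)-S'(w,v)j=2S(w,v)k$. By right linearity, $S(w,v)=\kappa\,w^*v$ for some function $\kappa$. It follows that $\partial_\mu f=\kappa\mu$ for all imaginary $\mu$.

Applying $[X_u,X_w]$ to $X_vf$ gives
$$2(X_v\kappa)\im(u^*w)=(X_u\kappa)\,w^*v-(X_w\kappa)\,u^*v.$$
So $v\mapsto(X_v\kappa)\mu$ is right linear for every imaginary $\mu$. Taking $\mu=i$ and $\mu=j$, we get $X_{vi}\kappa=(X_v\kappa)i=-(X_v\kappa)i$. Hence $\kappa$ is constant.

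The function $f-\kappa\zeta$ is then killed by all the $X_wX_v$. It is independent of $b$, and by \eqref{eqcr} it is affine in $a$.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
By Theorem \ref{cr}, paragraph \ref{slices} and Lemma \ref{liou}, each slice is the set of all isotropic lines in some subspace of $E$. This has the following consequence.

\smallskip\noindent{\sc Claim:} \emph{if some points of $\Lambda$ span a subspace $V$ of signature $(1,1)$ or $(2,1)$, then every isotropic line of $V$ belongs to $\Lambda$.}

\smallskip
Indeed, since $p-2\geq q$, the space $V^\perp$ contains an isotropic subspace $U$ of dimension $q$. By transversality, $U$ is free. The given points lie in $\Lambda_U$, and the claim follows.

Put a point of $\Lambda$ at $\infty$. By the claim for pairs, $\Lambda\setminus\{\infty\}=\Sigma\times\im\Ha$ for some subset $\Sigma$ of $E_1$, which is a graph over the coordinates $(c,a)$.

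By \eqref{pair} and transversality, the difference of two distinct points of $\Sigma$ is never isotropic. The space of such pairs is connected, and the difference is positive when the two points have the same coordinate $c$. So it is always positive.

The claim for triples now shows that $\Sigma$ contains the quaternionic affine line through any two of its points. Hence $\Sigma$ is an affine subspace of dimension $p-1$, and $\Lambda$ spans a subspace of dimension $p+1$. This contradicts our standing assumption that $\Lambda$ spans $E$ and $q\geq1$. Therefore $q'=0$ in Lemma \ref{span}, and $\Gamma$ is standard.\qed

\section{Compact quotients}\label{s:cq}

In this last section $\K=\C$, $p=2k\geq4$ and $q=1$. We write $\G=\mathsf{SU}(2k,2)$ and $\mathsf H=\mathsf{Sp}(k,1)$.

Kassel and Tholozan \cite{KT} proved that a discrete subgroup $\Gamma$ of $\G$ acts properly and cocompactly on $\G/\mathsf H$ if and only if it is Anosov and $\partial\Gamma$ has dimension $4k-1$. In our terms, this says that $\Gamma$ is full. Let $W$ be given by Theorem \ref{A}. By construction, it lies in an affine chart.

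\subsection{Proof of Theorem \ref{C}}
Identify $\G/\mathsf H$ with the orbit $\sJ$ of an antilinear map $j$ of $E$ such that $j^2=-1$ and $\br{ju,jv}=\overline{\br{u,v}}$. The form $\br{j\cdot,\cdot}$ is then complex bilinear and alternating. The elements of $\sJ$ that preserve a given negative plane form a translate of $\mathsf K/\mathsf K_{\mathsf H}$.

Consider the space
$$\mathcal Z=\{(y,j)\in W\times\sJ\mid j\text{ preserves }y\oplus T_y^\perp\}.$$
It is a bundle over $W$ with fibre $\mathsf K/\mathsf K_{\mathsf H}$. We need to show that the projection $F:\mathcal Z\to\sJ$ is a diffeomorphism.

Since $jy$ is always orthogonal to $y$, the pair $(y,j)$ lies in $\mathcal Z$ exactly when $jy=T_y^\perp$. Thus $\mathcal Z$ is the zero set of
$$\omega_j(y)=\br{jy,{\rm d}y}.$$
For each $j$, this is a holomorphic $1$-form on $W$ with values in a line bundle.

As a section over $W\times\sJ$, the form $\omega$ vanishes transversally. Indeed, the elements of the Lie algebra of $\G$ that kill $y$ move $jy$ in every direction orthogonal to $y\oplus T_y^\perp$. It follows that $\mathcal Z$ is oriented and has the same dimension as $\sJ$. Moreover, the local degree of $F$ at an isolated point of a fibre is the multiplicity of the corresponding zero of $\omega_j$.

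The group $\Gamma$ acts cocompactly on $\mathcal Z$ and properly on $\sJ$, so $F$ is proper. The zero set of each $\omega_j$ is then a compact analytic subset of an affine chart, hence finite.

Finally, $W$ is contractible and $\sJ$ retracts on $\mathsf K/\mathsf K_{\mathsf H}$, so $F$ is a homotopy equivalence. It induces a homotopy equivalence between the closed manifolds $\Gamma\backslash\mathcal Z$ and $\Gamma\backslash\sJ$, and therefore has degree $\pm1$. Since multiplicities are positive, each $\omega_j$ has exactly one zero, and this zero is simple. Hence $F$ is a diffeomorphism, and $\Gamma\backslash\G/\mathsf H$ fibres over the projective manifold $W/\Gamma$.\qed

\end{document}
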